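\documentclass[11pt]{amsart}
\usepackage{fullpage,amsthm,amsmath,amssymb,url}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\diver}{\operatorname{div}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ppn}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}

\title{A Partial Data Result for H\"older Conductivities \\ in Arbitrary Geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact connected Riemannian manifold of dimension at least three, we prove that the Dirichlet--to--Neumann map on an arbitrary open subset of the boundary determines a conductivity that is H\"older continuous of order greater than $1/2$. We show that this fails for every order less than $1/2$, even on the Euclidean ball.
\end{abstract}

\maketitle

\section{Introduction}

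The question whether the conductivity of a body can be found from voltages and currents at its surface goes back to Calder\'on \cite{cald}. Let $\Omega\subset\R^n$ be a bounded smooth domain, and let $\gamma$ be a bounded function with a positive lower bound. Each $f\in H^{1/2}(\partial\Omega)$ is the trace of exactly one $u\in H^1(\Omega)$ with $\diver(\gamma\nabla u)=0$, and the Dirichlet--to--Neumann map $\Lambda_\gamma f=\gamma\partial_\nu u$ records the resulting current. One asks whether $\Lambda_\gamma$, or a part of it, determines $\gamma$. We consider only $n\ge3$.

For data on the whole boundary, the theorem of Sylvester and Uhlmann \cite{su} was extended to $C^1$ conductivities by Haberman and Tataru \cite{ht}, to Lipschitz conductivities by Caro and Rogers \cite{cr}, and to $W^{1,n}$ in \cite{hab,cjlt1}. Recently Liu \cite{liu} proved uniqueness in $C^\alpha$ for $n=3$ and $\alpha>0.8146\ldots$. Chen, Jiang, Liu and Tao \cite{cjlt2} proved it in $W^{1,2}$, and in $C^\alpha$ for $\alpha>\sqrt3-1$. They also announced the range $\alpha>11/16$ for $n=3$. All of these results are Euclidean. For bounded measurable conductivities uniqueness fails \cite{oai2}.

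Results for partial data have required more regularity. The theorems of Bukhgeim and Uhlmann \cite{bu} and of Kenig, Sj\"ostrand and Uhlmann \cite{ksu} concern $C^2$ conductivities and special subsets of the boundary. Knudsen \cite{knu} extended the first to $W^{3/2+\eta,2n}$. Rodriguez \cite{rod} treated the same class on the admissible manifolds of \cite{dksu}, with currents measured on about half of the boundary, and deduced a version of the second. Krupchyk and Uhlmann \cite{ku} lowered the Euclidean assumption to $C^{1,\eta}\cap H^{3/2}$ or $W^{1,\infty}\cap H^{3/2+\eta}$. Finally, a recent preprint of OpenAI \cite{oai} proves that a $C^\infty$ metric, or a $C^\infty$ conductivity, is determined by measurements on an arbitrary boundary patch.

We work on a compact connected manifold $M$ with smooth boundary and a known smooth metric $g$. If $\diver(\gamma\nabla u)=0$ in $M$ and $u|_{\partial M}=f$, then $\Lambda_\gamma f$ is defined by
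$$
\la\Lambda_\gamma f,v|_{\partial M}\ra=\int_M\gamma\la\nabla u,\nabla v\ra\,dV,\qquad v\in H^1(M).
$$
Our main result is the following.

\begin{thm}\label{thm1}
Let $(M,g)$ be as above, of dimension $n\ge3$, and let $\Gamma\subseteq\partial M$ be open and nonempty. Let $\gamma_1,\gamma_2\in C^\alpha(M)$ be positive, where $\alpha>1/2$. If
\begin{equation}\label{data}
\Lambda_{\gamma_1}f|_\Gamma=\Lambda_{\gamma_2}f|_\Gamma\quad\text{for all }f\in C_0^\infty(\Gamma),
\end{equation}
then $\gamma_1=\gamma_2$.
\end{thm}

Compared with the main theorem of \cite{rod}, this saves a full derivative. It also removes admissibility, the restriction on the measured set, and the hypotheses on the boundary values of $\gamma_j$ and $\partial_\nu\gamma_j$. Even for full Euclidean data it improves the H\"older exponents of \cite{liu,cjlt2}. The exponent $1/2$ cannot be lowered.

\begin{thm}\label{thm2}
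Let $\Omega\subset\R^n$, $n\ge3$, be a bounded smooth domain that meets $\{x_n<0\}$, and let $\Gamma=\partial\Omega\cap\{x_n>0\}$. For every $0<\alpha<1/2$ there are distinct positive $\gamma_1,\gamma_2\in C^\alpha(\overline\Omega)$ satisfying \eqref{data}.
\end{thm}

Thus on a ball uniqueness fails for every $\Gamma$ that is not dense. The proof also shows that Liu's unique continuation theorem for scalar $C^{1/2}$ conductivities \cite{liu} has the optimal exponent. We do not settle uniqueness at the endpoint $\alpha=1/2$, and Theorem \ref{thm2} says nothing about full data.

The strategy for Theorem \ref{thm1} comes from \cite{oai}, although we use no result of that paper. Suppose the conductivities and their Green functions agree in a ball. The two Green functions then combine into a kernel $K(x,y)$ that solves the first equation in $x$ and the second in $y$. As in \cite{oai}, we continue $K$ beyond the ball and estimate it on surfaces that shrink to the diagonal. The new ingredient is an estimate that tolerates H\"older coefficients. We use negatively curved conformal metrics and an energy identity for $\Delta_x-\Delta_y$, related to that of Mukhometov \cite{muk}. At scale $\delta$, the errors linear in the oscillation of $\gamma_j$ average out along the diagonal. The quadratic errors have size $\delta^{2\alpha-2}$, and they are smaller than the main term $\delta^{-1}$ when $\alpha>1/2$. It follows that $K$ has a singularity of finite order, and its leading coefficient gives $\gamma_1=\gamma_2$.

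Section 2 contains the Carleman estimates. We construct $K$ in Section 3 and bound it in Section 4. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6, and two local lemmas in Appendix A.

\section{Carleman Estimates}

Outside Section 6 we assume $1/2<\alpha<1$. Conductivities are positive and of class $C^\alpha$, functions are real valued, and weak solutions of $\diver(\gamma\nabla v)=0$ are called $\gamma$--harmonic. We use the interior Schauder estimates \cite[Theorem 8.32]{gt} freely. Replacing $(g,\gamma)$ by $(\omega g,\omega^{1-n/2}\gamma)$, with $\omega>0$ smooth, preserves the Dirichlet form. It therefore preserves $\gamma$--harmonic functions and Green functions.

For open sets $D',D''\subseteq D$, we say that $(D',D'',D)$ \emph{has exponent} $\theta$ if
$$
\|v\|_{L^2(D'')}\le C\|v\|_{L^2(D')}^\theta\|v\|_{L^2(D)}^{1-\theta}
$$
for all $\gamma$--harmonic $v\in L^2(D)$. By H\"older's inequality the same then holds for $v$ with values in a Hilbert space. A smooth function $\phi$ is a \emph{Carleman weight} if $\nabla\phi\ne0$ and
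$$
\nabla^2\phi(\nabla\phi,\nabla\phi)+\nabla^2\phi(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\phi,\ |\xi|=|\nabla\phi|.
$$
In the next lemma we conjugate by a smoothed conductivity, as in \cite{knu,rod,liu}.

\begin{lem}\label{three}
Let $D'\subseteq D$ and $D''\Subset O\Subset D$ be open subsets of a coordinate patch, and let $\phi$ be a Carleman weight on $\overline O$. Suppose that $c_0<c_1<c_2$, that $\phi\ge c_1$ on $D''$, and that
$$
\partial O\subseteq\{\phi<c_0\}\cup(D'\cap\{\phi<c_2\}).
$$
Then $(D',D'',D)$ has exponent $(c_1-c_0)/(c_2-c_0)$.
\end{lem}

\begin{proof}
Put $P_\tau=e^{\tau\phi}\Delta e^{-\tau\phi}$ and $\|w\|_s=\|(\tau^2+|D|^2)^{s/2}w\|_{L^2}$. H\"ormander's estimate \cite[Chapter VIII]{hor} states that $\|w\|_2\le C\tau^{1/2}\|P_\tau w\|_0$ for large $\tau$ and $w$ supported near $\overline O$. Apply it to a cutoff of $(\tau^2+|D|^2)^{-1/2}w$. The commutators contribute $C\tau^{1/2}\|w\|_0$, which can be absorbed, so $\|w\|_1\le C\tau^{1/2}\|P_\tau w\|_{-1}$. Hence, for $v\in H^1$ supported in $\overline O$ with $\Delta v=\diver F+f$,
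\begin{equation}\label{carl1}
\tau^{1/2}\|e^{\tau\phi}v\|+\tau^{-1/2}\|e^{\tau\phi}\nabla v\|\le C\|e^{\tau\phi}F\|+C\tau^{-1}\|e^{\tau\phi}f\|
\end{equation}
in $L^2$ norms. The same holds if instead $\diver(\gamma\nabla v)=\diver F+f$. Indeed, if $\bar\sigma$ is the mollification of $\gamma^{1/2}$ at scale $1/\tau$, then
$$
\Delta(\bar\sigma v)=\bar\sigma^{-1}\big[\diver\big(F+(\bar\sigma^2-\gamma)\nabla v\big)+f\big]+v\Delta\bar\sigma .
$$
Applying \eqref{carl1} to $\bar\sigma v$ produces the errors $\tau^{-\alpha}\|e^{\tau\phi}\nabla v\|+\tau^{1-\alpha}\|e^{\tau\phi}v\|$, which are absorbed because $\alpha>1/2$.

Now let $v$ be $\gamma$--harmonic, and multiply it by a cutoff in $C_0^\infty(O)$ that equals $1$ except very near $\partial O$. With Caccioppoli's inequality we get
$$
e^{\tau c_1}\|v\|_{L^2(D'')}\le Ce^{\tau c_2}\|v\|_{L^2(D')}+Ce^{\tau c_0}\|v\|_{L^2(D)}
$$
for large $\tau$, and trivially for bounded $\tau\ge0$. Optimize in $\tau$.
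\end{proof}

\begin{cor}\label{ucp}
(a) If $D$ is connected, $D'\ne\emptyset$ and $D''\Subset D$, then $(D',D'',D)$ has a positive exponent. In particular, $\gamma$--harmonic functions have unique continuation from open sets.

(b) Let $D'$ be the part of $D$ on one side of a smooth hypersurface through $x_0\in D$. For each $\theta<1$ there is a neighborhood $D''$ of $x_0$ such that $(D',D'',D)$ has exponent $\theta$.
\end{cor}

\begin{proof}
If $\nabla\psi\ne0$ on a compact set, then $e^{\mu\psi}$ is a Carleman weight there for large $\mu$. Taking $\psi=-|x-x_0|$ on an annulus gives a three ball inequality, and a chain of balls gives (a). For (b), choose $\psi$ with $\psi(x_0)=0$, $\nabla\psi(x_0)\ne0$, and $\psi\le-|x-x_0|^2$ outside $D'$. Take $\phi=e^{\mu\psi}-1$, $O=\{|x-x_0|<\rho,\ \phi<\epsilon\}$, $c_1=-\epsilon$ and $c_2=2\epsilon$, with $\rho$ small and fixed. We may choose $c_0<0$ independently of $\epsilon$, so the exponent tends to $1$ as $\epsilon\to0$.
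\end{proof}

From here until the proof of Theorem \ref{thm1}, $g$ is a metric on $\R^n$ that is Euclidean near $0$ and near infinity. With $\varrho=|x|$, we assume that
\begin{equation}\label{model}
g=d\varrho^2+\varrho^2h_\varrho,\qquad\tfrac12|\xi|\le|\xi|_g\le2|\xi|,\qquad\sec_g\le1,\qquad\nabla^2\varrho^2\ge g,
\end{equation}
where the $h_\varrho$ are metrics on the sphere. For $A\ge1$ and $r\in\R$ put
$$
\Psi=A(|x|^2-r),\qquad\tilde g=e^{2\Psi}g,\qquad d=\text{the distance function of }\tilde g .
$$
The curvature of $\tilde g$ on a plane $\Pi$ is
$$
e^{-2\Psi}\big(\sec_g\Pi-\operatorname{tr}_\Pi\nabla^2\Psi-|\nabla\Psi|^2+|\nabla_\Pi\Psi|^2\big)\le-e^{-2\Psi}.
$$
So $\tilde g$ is a Cartan--Hadamard metric, and $d$ is convex on $\R^n\times\R^n$ and smooth off the diagonal. If the curvature is at most $-\kappa^2$ along the geodesic from $x$ to $y$, the second variation formula gives
\begin{equation}\label{hess}
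\nabla^2d\big((v,w),(v,w)\big)\ge\int_0^d|J'|^2+\kappa^2|J|^2 .
\end{equation}
Here $J$ is the Jacobi field whose end values are the components $v^\perp,w^\perp$ normal to the geodesic.

We turn to an estimate in two variables. Let $\lambda=\ell^{-\epsilon}$ and $1\le A\le\lambda^2$. We write $a\lesssim b$ for $a\le C\lambda^Cb$, where $C$ is independent of $\epsilon,\ell,A,r$. We always choose first $\epsilon$ and then $\ell$ small. Thus $\lambda$ is large, but the factors $C\lambda^C$ are dominated by each of the finitely many fixed powers of $1/\ell$ that occur. Put
$$
\Box=\Delta_x-\Delta_y,\qquad\partial_z=\partial_x+\partial_y,\qquad
\mathcal R=\{(x,y):|x|<2,\ e^{|\Psi(x)|}<3\lambda,\ d(x,y)<\lambda^3\ell\},
$$
where the Laplacians are those of $g$. For $(x,y)\in\mathcal R$, the function $\Psi$ varies by $o(1)$ along the geodesic from $x$ to $y$. There $\tilde g$, its inverse and their derivatives are $\lesssim1$. With the first variation formula this gives
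\begin{equation}\label{dist}
\tfrac13e^{\Psi(x)}|x-y|\le d\le3e^{\Psi(x)}|x-y|,\qquad|\partial d|\le C\lambda,\qquad|\partial_zd|\lesssim\ell .
\end{equation}

\begin{ppn}\label{carl2}
Fix $p\ge2n$. Let $\ell/12\le t\le\ell$ and $\rho=(d-t)_+$. For all $f\in C_0^\infty(\mathcal R)$,
$$
\int\ell^{-2}\rho^p|\partial_zf|^2+\rho^{p-2}f^2\lesssim\int\rho^{p+1}\big(\ell^{-1}|\Box f|^2+\ell|\Delta_yf|^2\big).
$$
\end{ppn}

\begin{proof}
We first take gradients, norms and volumes with respect to $\tilde g$, and write $\tilde\Delta$, $\tilde\Box$ for its operators. Let $\xi=\nabla_xf$ and $\zeta=\nabla_yf$, and identify the two tangent spaces by parallel transport. For a vector field $Z$ and a metric of any signature,
\begin{equation}\label{rel}
\int\Delta f\,Zf=-\int\la\nabla_{\nabla f}Z,\nabla f\ra+\frac12\int\diver Z\,\la\nabla f,\nabla f\ra .
\end{equation}
Use this for the metric $\tilde g\oplus(-\tilde g)$ and $Z=\rho^pX$, where $X=(\nabla_xd,-\nabla_yd)$. Since $Xd=0$, we obtain
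$$
\int p\rho^{p-1}(Xf)^2+\rho^p\,\nabla^2d\big((\xi,-\zeta),(\xi,-\zeta)\big)
=-\int\rho^p\,\tilde\Box f\,Xf+\frac12\int\rho^p\,\tilde\Box d\,(|\xi|^2-|\zeta|^2).
$$
Up to sign, $Xf$ is the component of $\xi+\zeta$ along the geodesic. By \eqref{hess},
$$
\ell^{-1}|(\xi+\zeta)^\perp|^2+\ell|\zeta^\perp|^2\lesssim\nabla^2d\big((\xi,-\zeta),(\xi,-\zeta)\big).
$$
By Hessian comparison, $\tilde\Delta_xd$ and $\tilde\Delta_yd$ differ from $(n-1)/d$ by $\lesssim\ell$, so $|\tilde\Box d|\lesssim\ell$. Also $\big||\xi|^2-|\zeta|^2\big|\le|\xi+\zeta|(|\xi+\zeta|+2|\zeta|)$. Young's inequality therefore gives
\begin{equation}\label{vir}
\int\rho^p\big(\ell^{-2}|\xi+\zeta|^2+|\zeta^\perp|^2\big)\lesssim\int\ell^{-1}\rho^{p+1}|\tilde\Box f|^2+\ell^2\rho^p|\zeta|^2 .
\end{equation}

Next use \eqref{rel} in $y$ alone, with $Z=\rho^{p+1}\nabla_yd$. We have $\nabla_y^2d\ge0$ and $\rho\tilde\Delta_yd\le n\le(p+1)/2$. Hence
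$$
\int\rho^p|\zeta|^2\le C\int\rho^p|\zeta^\perp|^2+C\int\rho^{p+2}|\tilde\Delta_yf|^2 .
$$
Integrating $\diver_y(\rho^{p-1}f^2\nabla_yd)$ gives $\int\rho^{p-2}f^2\le C\int\rho^p|\zeta|^2$. The last term of \eqref{vir} can now be absorbed. Since $|\partial_zf|\lesssim|\xi+\zeta|+\ell|\zeta|$ and $\rho\lesssim\ell$, the proposition holds with $\tilde\Box,\tilde\Delta_y$ in place of $\Box,\Delta_y$.

Apply this to $\omega f$, where $\omega=e^{(2-n)(\Psi(x)+\Psi(y))/2}$. We have
$$
\tilde\Delta_x(\omega f)=\omega e^{-2\Psi(x)}(\Delta_xf+q(x)f),\qquad|q|\lesssim1,
$$
and likewise in $y$. So $|\tilde\Box(\omega f)|\lesssim|\Box f|+\ell|\Delta_yf|+|f|$ and $|\tilde\Delta_y(\omega f)|\lesssim|\Delta_yf|+|f|$. The terms in $|f|$ are absorbed on the left.
\end{proof}

\section{The Mixed Green Function}

Let $S_a=\{a<|x|<3\}$ and $U=S_1$, and let $\gamma_1,\gamma_2$ be conductivities near $\overline S_{1/2}$. Let $G_1,G_2$ be symmetric kernels on $S_{1/2}\times S_{1/2}$, continuous off the diagonal, with
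$$
-\diver(\gamma_j\nabla G_j(x,\cdot))=\delta_x,\qquad|G_j(x,y)|\le C|x-y|^{2-n}.
$$
Theorem \ref{thm1} will follow from a local statement, whose proof ends in Section 5.

\begin{ppn}\label{local}
If $\gamma_1=\gamma_2$ on $U$ and $G_1=G_2$ on $U\times U$, then $\gamma_1=\gamma_2$ on $S_a$ for some $a<1$.
\end{ppn}

Assume these hypotheses. A \emph{bisolution} is a continuous function on an open subset of $S_{1/2}\times S_{1/2}$ that is $\gamma_1$--harmonic in $x$ and $\gamma_2$--harmonic in $y$. By the Schauder estimates in each variable, $\partial_x^\beta\partial_y^{\beta'}$ of a bisolution is continuous for $|\beta|,|\beta'|\le1$ and is bounded by local $L^2$ norms. In particular, $L^2$ limits of bisolutions are bisolutions. Bisolutions have unique continuation, by Corollary \ref{ucp} applied on products of balls. Following \cite{oai}, we define a bisolution on $\mathcal C=\{x\ne y,\ \max(|x|,|y|)>1\}$ by
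$$
K(x,y)=G_1(x,y)\ \text{ if }y\in U,\qquad K(x,y)=G_2(x,y)\ \text{ if }x\in U .
$$

The next lemma is a cross theorem. Its spectral proof goes back to \cite{zah,zer}.

\begin{lem}\label{cross}
Suppose that $(D',D'',D)$ has exponent $\theta_1$ for $\gamma_1$, that $(E',E'',E)$ has exponent $\theta_2$ for $\gamma_2$, and that $\theta_1+\theta_2>1$. Let $F$ be a bounded bisolution on $(D'\times E)\cup(D\times E')$. Then $F|_{D'\times E''}$ extends to a bisolution on $(D'\cup D'')\times E''$.
\end{lem}

\begin{proof}
Let $R$ be the restriction map from the $\gamma_1$--harmonic functions in $L^2(D)$ to $L^2(D')$. For $k\ge0$ let $\Pi_k$ be the spectral projection of $RR^*$ for $(e^{-2k-2},e^{-2k}]$, and let $\Pi_\infty$ be the projection onto its kernel. Put $F_k(\cdot,y)=\Pi_kF(\cdot,y)$. This is $\gamma_2$--harmonic in $y$, and in $L^2$ norms
$$
\|F_k\|_{D'\times E}\le C,\qquad\|F_k\|_{D'\times E'}\le Ce^{-k}.
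$$
Hence $\|F_k\|_{D'\times E''}\le Ce^{-\theta_2k}$, and similarly $F_\infty=0$ on $D'\times E''$. The bisolution $R^*(RR^*)^{-1}F_k$ extends $F_k$ to $D\times E''$, with norm at most $Ce^{(1-\theta_2)k}$. Its norm on $D''\times E''$ is therefore at most $Ce^{(1-\theta_1-\theta_2)k}$. Sum over $k$.
\end{proof}

\begin{lem}\label{lewy}
Let $x_0\ne y_0$ lie in $S_{1/2}$, and let $t=d(x_0,y_0)$. A bisolution defined on the side $\{d>t\}$ near $(x_0,y_0)$ extends to a neighborhood of $(x_0,y_0)$.
\end{lem}

\begin{proof}
We may replace $g$ by $\tilde g$. Use normal coordinates at $x_0$ and $y_0$, with the last axes pointing along $\nabla_xd$ and $\nabla_yd$. By \eqref{hess} there is a small $c>0$ such that
$$
d(x,y)-t\ge a(x)+a(y),\qquad a(x)=x_n+4c|x'|^2-cx_n^2,
$$
for $|x|,|y|\le2\rho$ and small $\rho$. The function
$$
\phi=a-c|x'|^2-ca^2=x_n+3c|x'|^2-2cx_n^2+O(|x|^3)
$$
is a Carleman weight at $0$. We shrink $\rho$ so that it is one for $|x|\le2\rho$, and so that $\partial_{x_n}d>0$. For small $h$ let
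\begin{align*}
D&=\{|x|<2\rho,\ a>-h\},&O&=\{|x|<\rho,\ -h+h^3<a<h+3h^3\},\\
D'&=D\cap\{a>h+h^3\},&D''&=D\cap\{|x'|<h^2,\ -h^3<a<h+2h^3\}.
\end{align*}
On $\overline O\cap\{|x|=\rho\}$ we have $\phi\le2h-c\rho^2/2$. So Lemma \ref{three} applies with
$$
c_0=-h-ch^2+2h^3,\qquad c_1=-2h^3,\qquad c_2=h-ch^2+4h^3,
$$
and its exponent exceeds $1/2$. Define $E,E',E''$ in the same way. On $(D'\times E)\cup(D\times E')$ we have $d\ge t+h^3$, so Lemma \ref{cross} gives a bisolution on $(D'\cup D'')\times E''$. From a point of $D''\times E''$ with $d>t$ we reach $D'\times E''$ by increasing $x_n$, without leaving $\{d>t\}$. By unique continuation, the new bisolution agrees with the given one at that point.
\end{proof}

\begin{ppn}\label{ext}
For some $a<1$, $K$ extends to a bisolution on $\{(x,y)\in S_a\times S_a:x\ne y\}$.
\end{ppn}

\begin{proof}
Let $Z=\{0.55<|y|<0.65\}$. For $|x_0|=1$ put
$$
D=B(x_0,0.1),\quad D'=D\cap U,\qquad E=S_{1/2}\setminus\overline B(x_0,0.2),\quad E'=E\cap U,\quad E''=Z .
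$$
By Corollary \ref{ucp}, Lemma \ref{cross} applies for some neighborhood $D''$ of $x_0$, which we take to be a box in polar coordinates. These extensions agree with each other, by unique continuation along rays. So for some $a\in(0.9,1)$, $K$ extends to $S_a\times Z$, and in the same way to $Z\times S_a$.

Fix $A\ge1$ and $r=0$. Rays from the origin are geodesics of $\tilde g$, and convexity gives two facts.
\begin{enumerate}
\item[(i)] If $x\ne y$ and $|x|\ge|y|$, then $d(x,y)$ increases as $x$ moves outward on its ray.
\item[(ii)] Off the diagonal, $d$ has positive derivative along the outward radial flow that multiplies $d(0,x)$ and $d(0,y)$ by the same factor.
\end{enumerate}
Let $\mathcal D_t=\{(x,y)\in S_{0.6}\times S_{0.6}:d>t\}$. Call $t>0$ \emph{good} if $K$ extends from $\mathcal D_t\cap\mathcal C$ to a bisolution on $\mathcal D_t$. By (i) and unique continuation, such an extension is unique and agrees with the extensions to $S_a\times Z$ and $Z\times S_a$. Large $t$ are good, and so is any positive decreasing limit of good values.

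Let $t_0$ be twice the $\tilde g$--radius of the ball $\{|x|\le a\}$. Suppose $t>t_0$ is good, and consider the compact set
$$
\Sigma=\{d=t,\ 0.6\le|x|\le1,\ 0.6\le|y|\le1\}.
$$
If a point of $\Sigma$ has $|y|=0.6$, then $|x|>a$, so $K$ has already been extended near it. The same is true if $|x|=0.6$. At all other points of $\Sigma$, Lemma \ref{lewy} applies.

Choose the resulting neighborhoods to be flow boxes for (ii) over open subsets of $\{d=t\}$. A point of $S_{0.6}\times S_{0.6}$ that lies in two boxes, or in a box and in $\mathcal C$, flows into $\mathcal D_t$ without leaving that intersection. So all the extensions agree. Together with $\mathcal C$ and $\mathcal D_t$, the boxes cover $\mathcal D_{t'}$ for some $t'<t$. It follows that $t_0$ is good.

Finally, let $x\ne y$ lie in $S_a$. Then $d(x,y)\ge ce^{Aa'^2}$ with $c>0$ and $a'>a$ independent of $A$, whereas $t_0\le2e^{Aa^2}$. So $(x,y)\in\mathcal D_{t_0}$ for large $A$. The extensions for different $A$ agree by (i).
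\end{proof}

\section{Growth at the Diagonal}

We first regularize $K$. Let $\sigma_j=\gamma_j^{1/2}$. Fix an even function $\theta\in C_0^\infty(-1,1)$ with $\int_{\R^n}\theta(|b|)\,db=1$. For small $\delta$ put $m(x,x')=\delta^{-n}\theta(d_g(x,x')/\delta)$, where $d_g$ is the distance for $g$. Define
$$
V(x,y)=\iint m(x,x')m(y,y')\sigma_1(x')\sigma_2(y')K(x',y')\,dV(x')\,dV(y'),
$$
and set $V^\sharp=|\partial_zV|+\delta|\partial\partial_zV|$. Here $\partial$ denotes derivatives in all $2n$ variables. Let $f^*(x,y)$ be the root mean square of $f$ over $B(x,100\delta)\times B(y,100\delta)$. The following lemma is proved in Appendix A.

\begin{lem}\label{reg}
At points $(x,y)$ such that $K$ is a bisolution on $B(x,200\delta)\times B(y,200\delta)$,
\begin{equation}\label{reg1}
\begin{gathered}
|V-\sigma_1\sigma_2K|\le C\delta^\alpha K^*,\qquad|\partial^\beta V|\le C_\beta\delta^{-|\beta|}K^*,\\
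|\partial^\beta\Delta_xV|+|\partial^\beta\Delta_yV|\le C_\beta\delta^{\alpha-2-|\beta|}K^*.
\end{gathered}
\end{equation}
Moreover $\Box V=\partial_z\cdot F+F_0$, where
\begin{equation}\label{reg2}
|F|\le C\delta^{\alpha-1}K^*,\qquad|F_0|\le C\delta^{2\alpha-2}K^*+C\delta^{\alpha-1}(V^\sharp)^*.
\end{equation}
\end{lem}

Fix $r_0\in(a^2,1)$ and a small $\ell_1>0$. For $r_0\le r\le4$ and $0<\ell<\ell_1$ define
$$
N(r,\ell)=1+\sup\{|K(x,y)|:r\le|x|^2\le4,\ \ell\le|x-y|\le\ell_1\}.
$$
This is finite by Proposition \ref{ext}. The main estimate of the paper is the following.

\begin{lem}\label{step}
There are $\epsilon\in(0,1/10)$ and $C>0$ such that, if $\ell$ is small enough, $\ell^\epsilon\le\eta\le1$ and $r_0+\eta\le r\le1$, then
$$
N(r,\ell)\le\ell^{-C}B,\qquad B=\max\big\{N(r-\eta,\ell^{1-\epsilon}/100),\ N(r+\eta,\ell^{1+\epsilon}/100)\big\}.
$$
\end{lem}

\begin{proof}
We use the notation of Proposition \ref{carl2}, with $A=\eta^{-1}\log\lambda$ and $t=\ell/12$. For $0\le i\le10$ let
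$$
\mathcal L_i=\Big\{(x,y):-\log\lambda+\tfrac i{10}<\Psi(x)<\log\lambda+1-\tfrac i{10},\quad d<\big(1-\tfrac i{20}\big)\lambda^3\ell\Big\}\subseteq\mathcal R .
$$
By \eqref{dist},
\begin{equation}\label{collar}
|K|\le B\quad\text{on }(\mathcal L_0\setminus\mathcal L_{10})\cap\{d\ge t\}.
\end{equation}
Consider a point in the supremum defining $N(r,\ell)$. If $|x|^2\ge r+\eta$ or $|x-y|\ge\ell^{1-\epsilon}$, then $|K|\le B$ there. Otherwise $d\ge4t$, and the $\ell^2$--neighborhood of the point lies in $\mathcal L_0\cap\{d>2t\}$. By the interior estimates it therefore suffices to show that
$$
\mathcal N:=\sup_{0<\mu\le t}\mu^J\|K\|_{L^2(\mathcal L_0\cap\{d>t+\mu\})}\lesssim B
$$
for a large $J$ depending only on $n$. We know that $\mathcal N$ is finite.

Fix $0<\mu\le t/8$, and put
$$
\delta=\mu/\lambda^2,\qquad h=\delta/\sqrt\ell,\qquad f_h(x,y)=\int f(x+hb,y+hb)\,\theta(|b|)\,db .
$$
For $1\le i\le8$ let
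$$
\mathcal R_i=\mathcal L_i\cap\{d>t+i\mu\},\qquad w=\frac{d-t}\mu,\qquad\|f\|_i=\|w^{n+8-i}f\|_{L^2(\mathcal R_i)}.
$$
By \eqref{dist}, a displacement of size $O(\delta)$ changes $d$ by much less than $\mu$. So does a diagonal translation of size $h$. Both change $\Psi$ by $o(1)$. Hence both map $\mathcal R_{i+1}$ into $\mathcal R_i$, and
$$
\|f^*\|_{i+1}+\|f_h\|_{i+1}+h\|(\partial_zf)_h\|_{i+1}\lesssim\|f\|_i,\qquad\|f-f_h\|_{i+1}\lesssim h\|\partial_zf\|_i .
$$
Put $Q=\|K\|_1+\delta^{-C_1}B$, where $C_1=C_1(n)$ is chosen in Claim 1.

\medskip\noindent\textbf{Claim 1:} If $i=2$ and $f$ is $V$ or $\delta\partial V$, or if $i=6$ and $f=V_h$, then
\begin{equation}\label{claim1}
\ell^{-1}\|\partial_zf\|_{i+2}+\delta^{-1}\|f\|_{i+2}\lesssim\sqrt{\delta/\ell}\,\big(\|\Box f\|_i+\ell\|\Delta_yf\|_i\big)+Q .
\end{equation}

Let $\chi$ be a cutoff supported in $\mathcal L_i$ and equal to $1$ on $\mathcal L_{i+1}$, with two derivatives bounded by $C\ell^{-2}$. Apply Proposition \ref{carl2} to $\chi f$, with $t+i\mu$ in place of $t$ and $p+1=2(n+8-i)$. Only the values of $\chi f$ on $\{d\ge t+i\mu\}$ enter. We have $\rho\le\mu w$ on $\mathcal R_i$ and $\rho\ge\mu w/4$ on $\mathcal R_{i+2}$. Dividing by $\mu^p$ gives \eqref{claim1}, apart from the terms in which $\chi$ is differentiated. In those terms $f$ depends only on the values of $K$ covered by \eqref{collar}. They are therefore at most $\delta^{-C_1}B$ for a suitable $C_1$.

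\medskip\noindent\textbf{Claim 2:} We have $\|V^\sharp\|_4\lesssim\sqrt\ell\,\delta^{\alpha-3/2}Q=h^{-1}\delta^{\alpha-1/2}Q$.

For $f=V$ and $f=\delta\partial V$, \eqref{reg1} gives $\|\Box f\|_2+\|\Delta_yf\|_2\lesssim\delta^{\alpha-2}Q$. Now apply Claim 1.

\medskip\noindent\textbf{Claim 3:} We have $\|\Box V_h\|_6+\ell\|\Delta_yV_h\|_6\lesssim\sqrt\ell\,\delta^{\alpha-2}Q$.

By \eqref{reg2} and Claim 2,
$$
\|(\Box V)_h\|_6\lesssim\big(h^{-1}\delta^{\alpha-1}+\delta^{2\alpha-2}+h^{-1}\delta^{2\alpha-3/2}\big)Q .
$$
To commute $\Box$ with the averaging, write
$$
\Box=(g^{jk}(x)-g^{jk}(y))\partial_{x_j}\partial_{x_k}+g^{jk}(y)(\partial_{x_j}-\partial_{y_j})\partial_{z_k}+\text{first order terms}.
$$
A diagonal translation of size $h$ changes the first coefficient by $O(h|x-y|)$ and the others by $O(h)$. Thus
$$
\|\Box V_h-(\Box V)_h\|_6\lesssim h\big(\ell\|\partial^2V\|_4+\|\partial\partial_zV\|_4+\|\partial V\|_4\big)
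\lesssim\big(\sqrt\ell\,\delta^{-1}+\delta^{\alpha-3/2}+\ell^{-1/2}\big)Q .
$$
Similarly, $\ell\|\Delta_yV_h\|_6\lesssim\ell(\delta^{\alpha-2}+h\delta^{-2})Q$. Since $\delta\le\ell$ and $1/2<\alpha<1$, every coefficient in these three bounds is at most $\sqrt\ell\,\delta^{\alpha-2}$. This proves Claim 3.

\medskip
Claims 1 and 3 give $\|V_h\|_8\lesssim\delta^{\alpha-1/2}Q$. Claim 2 gives the same bound for $\|V-V_h\|_8$. So \eqref{reg1} and \eqref{collar} imply
$$
\|K\|_{L^2(\mathcal L_0\cap\{d>t+8\mu\})}\lesssim\ell^{\alpha-1/2}Q+B .
$$
Take $J\ge\max(C_1,n+8)$. Summing over dyadic values of $w$ shows that $\mu^J\|K\|_1\lesssim\mathcal N$, and hence $\mu^JQ\lesssim\mathcal N+B$. Taking the supremum over $\mu$, we obtain
$$
\mathcal N\lesssim\ell^{\alpha-1/2}\mathcal N+B .
$$
For small $\epsilon$ and $\ell$ the first term on the right is absorbed.
\end{proof}

\begin{ppn}\label{poly}
There are $r_2<1$ and an integer $j$ such that $|K(x,y)|\le C|x-y|^{-j}$ for $r_2\le|x|^2\le4$ and $0<|x-y|\le\ell_1$.
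\end{ppn}

\begin{proof}
Fix $r_1\in(r_0,1)$ and a large $u_0$. Put
$$
v(r,u)=\log N(r,e^{-u}),\qquad b=r-r_1+e^{-\epsilon u},\qquad s=u/b^2,
$$
and let $\mathcal T=\{u\ge u_0/2,\ r\le2,\ b>0\}$. On $\mathcal T$ we have $r>r_0$ and $s\ge u/9$. If $u\le u_0$ or $r>1$, then $v\le Cu$; in the second case this holds because $K=G_2$.

At any other point of $\mathcal T$, take $\eta=\epsilon b/2+e^{-\epsilon u}$ and
$$
(r_\pm,u_\pm)=(r\pm\eta,\ (1\pm\epsilon)u+\log100).
$$
Since $e^{-\epsilon u_-}\ge2e^{-\epsilon u}$, we have $b_\pm\ge(1\pm\epsilon/2)b$. Both points therefore lie in $\mathcal T$, and
$$
s_\pm\le\frac{1\pm\epsilon+\epsilon^2/8}{(1\pm\epsilon/2)^2}\,s\le(1-\epsilon^2/16)s .
$$
Lemma \ref{step} gives $v(r,u)\le Cs+\max v(r_\pm,u_\pm)$. The iteration of this inequality terminates, since $s\ge u_0/18$ on $\mathcal T$. Summing a geometric series gives $v\le C's$ on $\mathcal T$. Any $r_2\in(r_1,1)$ now has the required property.
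\end{proof}

\section{Uniqueness for Partial Data}

We need two facts. The first is of a type going back to Bers \cite{bers}, and is proved in Appendix A.

\begin{lem}\label{bers}
Let $v$ be $\gamma$--harmonic in a punctured ball about $x$, with $|v(x+w)|\le|w|^{-m}$. Suppose that $m-\alpha$ is positive and not an integer. Then, near $w=0$,
$$
v(x+w)=P(w)+O(|w|^{\alpha-m}),\qquad|P(w)|\le C|w|^{-\lfloor m\rfloor},
$$
where $P$ is homogeneous of degree $-\lfloor m\rfloor$ and harmonic on $\R^n\setminus0$ for the constant metric $g(x)$. The constants are locally uniform in $x$.
\end{lem}

The second is a theorem of Dairbekov and Sharafutdinov \cite{ds}. A trace--free symmetric tensor field $b$ is \emph{conformal Killing} if the trace--free part of the symmetrization of $\nabla b$ is zero. This equation has injective symbol, so its distributional solutions are smooth. The theorem states that on a connected Riemannian manifold, such a field is zero if it vanishes on a hypersurface.

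\begin{proof}[Proof of Proposition \ref{local}]
Let $S=\{r_2<|x|^2<4\}$. All estimates below are locally uniform in $S$. Suppose that $|K|\le C|x-y|^{-j}$ near the diagonal for an integer $j\ge n-2$. By Proposition \ref{poly} this holds for some $j$. Lemma \ref{bers}, applied in each variable, gives
$$
K(x,x+w)=P(x,w)+O(|w|^{\alpha-j}),\qquad K(y-w,y)=P'(y,w)+O(|w|^{\alpha-j}).
$$
The functions $P$ and $P'$ are continuous, being locally uniform limits of rescalings of $K$. For $|w|=1$ and small $t>0$ we get $P(x,w)=P'(x+tw,w)+O(t^\alpha)$. Hence $P=P'$, and
\begin{equation}\label{dir}
|P(x+tw,w)-P(x,w)|\le Ct^\alpha .
\end{equation}

\noindent\textbf{Claim:} If $j=n-2+k$ with $k\ge1$, then $P=0$.

Let $q(x,w)=\chi(x)|w|_{g(x)}^{n-2+2k}P(x,w)$, where $\chi\in C_0^\infty(S)$. This is a homogeneous polynomial of degree $k$ in $w$, and it satisfies \eqref{dir}. Plancherel's theorem in $x$ gives
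$$
\int_{\R^n}\int_{|w|=1}|e^{it\xi\cdot w}-1|^2|\hat q(\xi,w)|^2\,dw\,d\xi\le Ct^{2\alpha}.
$$
The polynomials of degree $k$ form a finite dimensional space. So by compactness, for $1\le t|\xi|\le2$ the inner integral is at least $c\int|\hat q(\xi,w)|^2dw$. Summing over dyadic $t$, we find that the coefficients of $q$ satisfy
\begin{equation}\label{besov}
\|q(\cdot+b)-q\|_{L^2}\le C|b|^\alpha\quad\text{for all small }b\in\R^n .
\end{equation}

Fix $\varphi\in C_0^\infty(S\times(\R^n\setminus0))$ and put $\varphi_\ell(x,y)=\varphi(x,(y-x)/\ell)$. Form $V$ with $\delta=c\ell$, where $c$ is small and fixed. Let $\|\cdot\|$ denote the $L^2$ norm on an $O(\delta)$--neighborhood of the support of $\varphi_\ell$, divided by $\ell^{n/2-j}$. Thus $\|K\|\le C$.

By \eqref{besov} and the expansion of $K$, a diagonal translation of size at most $\delta$ changes $u=\sigma_1\sigma_2K$ by $O(\ell^\alpha)$ in this norm. So the diagonal mollification $u_0$ of $u$ at scale $\delta$ satisfies
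$$
\|u-u_0\|+\delta\|\partial_zu_0\|\le C\ell^\alpha .
$$
Insert $u=(u-u_0)+u_0$ in the definition of $V$. In the second term, move $\partial_z$ onto $u_0$ using \eqref{kernel} below. This gives $\|V^\sharp\|\le C\ell^{\alpha-1}$. Since $\partial_z\varphi_\ell=O(1)$, \eqref{reg2} yields
\begin{equation}\label{weak}
\ell^{1+j-n}\int\Box V\,\varphi_\ell\,dx\,dy=O(\ell^{2\alpha-1})\longrightarrow0 .
\end{equation}

In the coordinates $x$ and $w=(y-x)/\ell$, we have $\ell^jV\to\sigma_1(x)\sigma_2(x)P(x,w)$ uniformly on the support of $\varphi$, by \eqref{reg1}. The coefficients of $\ell\Box$ converge in $C^\infty$ to those of
$$
\mathcal X=-2g^{il}\partial_{x_i}\partial_{w_l}-w^s\partial_sg^{il}\,\partial_{w_i}\partial_{w_l}+2g^{il}\Gamma_{il}^s\partial_{w_s}=-2g^{il}\nabla_i\partial_{w_l},
$$
where $\nabla$ is the horizontal covariant derivative on the tangent bundle. So \eqref{weak} gives $\mathcal X(\sigma_1\sigma_2P)=0$ in the sense of distributions.

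Since $P$ is harmonic and homogeneous in $w$, there is a unique trace--free symmetric tensor field $b$ such that
$$
\sigma_1\sigma_2P=b^{i_1\dots i_k}(x)\,\partial_{w_{i_1}}\cdots\partial_{w_{i_k}}|w|_{g(x)}^{2-n}.
$$
The function $|w|_g$ is horizontally constant. A constant coefficient operator annihilates $|w|^{2-n}$ away from $0$ exactly when it is divisible by the Laplacian. The equation $\mathcal X(\sigma_1\sigma_2P)=0$ therefore says that $b$ is conformal Killing. On $S\cap U$ we have $K=G_2=O(|w|^{2-n})$, so $b=0$ there. Hence $b=0$ on $S$, which proves the claim.

\medskip
When $P=0$ we have $|K|\le C|x-y|^{\alpha-j}$. Lemma \ref{bers} with $m=j-\alpha$ then gives $|K|\le C|x-y|^{1-j}$. By induction we reach $j=n-2$, where $P=P'=c(x)|w|_{g(x)}^{2-n}$. Consider the flux
$$
\Phi(x)=\int\gamma_2(y)\la\nabla_yK(x,y),\nabla\chi(y)\ra\,dV(y),
$$
where $\chi\in C_0^\infty(S)$ equals $1$ near $x$. It is independent of $\chi$, so it is $\gamma_1$--harmonic in $S$. It equals $1$ on $S\cap U$, and hence on all of $S$.

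Let $\chi$ be a cutoff at scale $\ell$. Since $|\nabla_yK|\le C|x-y|^{1-n}$, we have
$$
1=-\gamma_2(x)\int K\Delta\chi\,dV+O(\ell^\alpha)\longrightarrow(n-2)|S^{n-1}|\,\gamma_2(x)c(x).
$$
The flux in the other variable gives the same identity with $\gamma_1$ in place of $\gamma_2$. Thus $\gamma_1=\gamma_2$ on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We return to $(M,g)$, and may assume $\alpha<1$. First we show that $\gamma_1=\gamma_2$ on $\Gamma$. Given $p\in\Gamma$, choose $f_k\in C_0^\infty(\Gamma)$ with supports shrinking to $p$ and $\la\Lambda_{\gamma_j}f_k,f_k\ra=1$. Their $\gamma_2$--harmonic extensions $u_k$ are bounded in $H^1$. Any weak limit is $\gamma_2$--harmonic with zero trace, so $u_k\to0$ in $L^2$. By Caccioppoli's inequality, $\nabla u_k\to0$ in $L^2$ outside each neighborhood of $p$. The Dirichlet principle gives
$$
1\le\int_M\gamma_1|\nabla u_k|^2\,dV\longrightarrow\gamma_1(p)/\gamma_2(p),
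$$
and the reverse inequality follows by symmetry.

Next we attach an exterior cap, as in \cite{ak,oai}. Enlarge $M$ to $\tilde M$ by pushing the boundary outward over a compact subset of $\Gamma$. Extend $g$ smoothly, and extend $\gamma_j$ to be constant on normal lines. Then $\gamma_j\in C^\alpha(\tilde M)$, and $\gamma_1=\gamma_2$ on $W=\tilde M^{int}\setminus M$. Let $G_j$ be the Dirichlet Green functions of $\tilde M$. They are symmetric and bounded by $Cd_g(x,y)^{2-n}$, by the standard theory \cite{gw}.

Suppose $u\in H_0^1(\tilde M)$ solves the first equation with a source in $C_0^\infty(W)$. Inside $M$, replace $u$ by the $\gamma_2$--harmonic function with the same trace. Functions in $H_0^1(\tilde M)$ have traces on $\partial M$ that are compactly supported in $\Gamma$. So by \eqref{data} and density, the new function solves the second equation with the same source. Hence $G_1=G_2$ on $W\times W$.

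Call an open set \emph{matched} if $\gamma_1=\gamma_2$ on it and $G_1=G_2$ on its square. Suppose that a geodesic ball $B(x_*,R)$ in $\tilde M^{int}$ is matched. In polar coordinates $(\rho,\omega)$ about $x_*$ we have $g=d\rho^2+\rho^2k_\rho$, where $k_\rho$ is smooth in $\rho\ge0$ and $k_0$ is the round metric. The inversion $x=R\omega/\rho$ gives
$$
R^{-2}\varrho^4g=d\varrho^2+\varrho^2k_{R/\varrho},\qquad\varrho=|x|.
$$
Replace $R/\varrho$ here by $R\chi(\varrho)/\varrho$, where $\chi\in C_0^\infty(0,\infty)$ is nonnegative and equals $1$ on $[1/4,4]$. The resulting metric on $\R^n$ tends to the Euclidean metric in $C^\infty$ as $R\to0$. It therefore satisfies \eqref{model} for $R\le R_0$, where $R_0$ is locally uniform in $x_*$.

After the conformal change, Proposition \ref{local} shows that $\gamma_1=\gamma_2$ on a strictly larger ball about $x_*$. That ball is matched, by unique continuation for $G_1-G_2$ in each variable. An increasing union of matched balls is matched. So if some ball about $x_*$ is matched, then so is $B(x_*,R_0)$. The set of points with a matched neighborhood is thus open and closed in $\tilde M^{int}$, and it contains $W$. Hence $\gamma_1=\gamma_2$ everywhere.
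\end{proof}

\section{Nonuniqueness}

We construct a solution that violates unique continuation by passing repeatedly from one mode to a higher one, in the manner of Miller \cite{mil} and Meshkov \cite{mes}. To keep the conductivity scalar, we speed up the decay of a mode by modulating $\gamma$ at twice its frequency. The passage from such a solution to nonuniqueness follows Daud\'e, Kamran and Nicoleau \cite{dkn}. In this section $0<\alpha<1/2$, the metric is Euclidean, and $L=\diver(\gamma\nabla\,\cdot\,)$.

\begin{ppn}\label{example}
On a half space $\{(x,y,t)\in\R^3:t>-T\}$ there are $\gamma\in C^\alpha$ with $1/2\le\gamma\le3/2$, $u\in C^\infty$ and $q\in L^\infty$ such that $Lu=qu$. Moreover $u=0$ for $t\ge0$, and $u\ne0$ on a dense subset of $\{t<0\}$.
\end{ppn}

\begin{proof}
Let $k_1$ be large and $k_{j+1}=k_j(1+k_j^{-\alpha}/4)$. Then $k_j\ge cj^{1/\alpha}$, so $T=5\sum k_j^{-1/2}$ is finite. Divide $(-T,0)$ into consecutive blocks, the $j$th consisting of five stages of length $k_j^{-1/2}$.

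Write $k=k_j$, $k'=k_{j+1}$ and $\epsilon=k^{-\alpha}$. In the $j$th block we pass from a multiple of $e^{-kt}\cos kx$ to a multiple of $e^{-k't}\cos k'y$, keeping $|Lu|\le C|u|$ with $C$ independent of $j$. The next block interchanges $x$ and $y$. All cutoffs below are fixed smooth profiles rescaled to a stage, and are constant near its ends. Put
$$
\gamma=1-\mu(t)\cos2kx,
$$
where $\mu$ rises from $0$ to $\epsilon$ in stage 1, equals $\epsilon$ in stages 2--4, and returns to $0$ in stage 5.

Let $X=kx$, and freeze $\mu$. Consider $-\gamma^{-1}\partial_X\gamma\partial_X$ on even functions with $f(X+\pi)=-f(X)$. At $\mu=0$ its eigenvalues are $1,9,25,\dots$, and they are simple. The Rayleigh quotient of $\cos X$ is $(2+\mu)/(2-\mu)$. So the lowest eigenvalue is $E(\mu)=1+\mu+O(\mu^2)$, with an eigenfunction $\phi_\mu=\cos X+O(\mu)$ in $C^\infty$.

\emph{Stage 1.} Put $\nu=k^{-1/2}$ and $\tau=t/\nu$. We take a constant multiple of
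$$
u=\exp\Big(-\nu^{-1}\int\sum_{m=0}^3\nu^m\kappa_m(\tau)\,d\tau\Big)\sum_{m=0}^3\nu^mf_m(\tau,X),\qquad\kappa_0=E(\mu)^{1/2},\quad f_0=\phi_\mu .
$$
We have $k^{-2}L=\nu^2\partial_\tau\gamma\partial_\tau+\partial_X\gamma\partial_X$. For $1\le m\le3$, the coefficient of $\nu^m$ in $k^{-2}Lu$ vanishes if
$$
(\partial_X\gamma\partial_X+\kappa_0^2\gamma)f_m+2\kappa_0\kappa_m\gamma f_0
$$
equals an expression in the earlier terms. Choose $\kappa_m$ to make this equation solvable in the symmetry class, and take the solution $f_m\perp f_0$. These corrections are uniformly bounded in $C^\infty$, and they vanish where $\mu$ is locally constant.

After removing the exponential factor, $Lu$ is $O(k^2\nu^4)=O(1)$ in $C^1(dX)$. Every function in the symmetry class vanishes at the zeros of $\cos X$, and $\sum\nu^mf_m$ is $C^1$--close to $\cos X$. Hence $|Lu|\le C|u|$.

\emph{Stages 2--4.} Here $u_1=e^{-\kappa t}\phi_\epsilon(kx)$, with $\kappa=kE(\epsilon)^{1/2}$, and $u_2=e^{-k't}\cos k'y$ are exact solutions. Note that $\kappa-k'\ge k\epsilon/5$. Let
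$$
u_0=c_1\chi_1(t)u_1+c_2\chi_2(t)u_2,
$$
where $\chi_2$ rises from $0$ to $1$ in stage 2 and $\chi_1$ falls from $1$ to $0$ in stage 4. The constant $c_1$ is inherited from stage 1. Choose $c_2$ so that the amplitudes $c_1e^{-\kappa t}$ and $c_2e^{-k't}$ agree at the middle of stage 3.

In stage 3 we have $Lu_0=0$, and we set $u=u_0$. In stages 2 and 4, the mode being cut off has an amplitude smaller than the other amplitude $a(t)$ by a factor at most $\exp(-k^{1/2-\alpha}/10)$. So $|\nabla u_0|\ge cka$, while $Lu_0$ and its derivatives are $O(k^{-\infty})a$. Put
$$
f=\frac{Lu_0}{2\gamma|\nabla u_0|^2},\qquad u=u_0-fu_0^2 .
$$
Then $Lu=-u_0(2fLu_0+4\gamma\nabla u_0\cdot\nabla f+u_0Lf)$, and so $|Lu|\le C|u|$.

\emph{Stage 5.} We repeat stage 1 with an additional factor $\cos k'y$. We now use even $\pi$--periodic functions of $X$, with $f_0=1$ and $\kappa_0=k'/k$, and the operator acting on $f_m$ is $\partial_X\gamma\partial_X$. Since $\sum\nu^mf_m$ is close to $1$, we again have $|Lu|\le C|u|$.

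The amplitude falls by a factor at most $\exp(-ck_j^{1/2})$ across the $j$th block, and each derivative costs a factor $Ck_j$. So $u$ extends smoothly by zero to $t\ge0$. Its zero set in each stage has empty interior. In the $j$th block, $|\gamma-1|\le k_j^{-\alpha}$ and $|\nabla\gamma|\le Ck_j^{1-\alpha}$. Since $\gamma=1$ at the ends of each block, the extension of $\gamma$ by $1$ is $C^\alpha$. Finally, set $q=Lu/u$ where $u\ne0$ and $q=0$ elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Regard $\gamma,u,q$ as functions of $(x_1,x_2,x_n)$. After a dilation, $\overline\Omega$ lies in an arbitrarily small ball $B$ about the origin. On such a ball, the solution of $Lv=qv$ with $v=1$ on $\partial B$ exists and satisfies $v\ge1/2$. It is $C^1$ in the interior. For small $c>0$, the function $v+cu$ is also a positive solution. Put
$$
\gamma_1=\gamma v^2,\qquad\gamma_2=\gamma(v+cu)^2 .
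$$
These are distinct $C^\alpha$ conductivities on $\overline\Omega$ that agree for $x_n\ge0$.

Let $w$ be $\gamma_1$--harmonic in $\Omega$ with trace $f\in C_0^\infty(\Gamma)$. Then $L(vw)=qvw$, so $vw/(v+cu)$ is $\gamma_2$--harmonic. It has the same trace $f$, and it equals $w$ for $x_n>0$. This gives \eqref{data}.
\end{proof}

\appendix

\section{}

\begin{proof}[Proof of Lemma \ref{reg}]
Fix $(x,y)$, and normalize $K^*(x,y)=1$. Then $|K|\le C$ within distance $50\delta$. We write $f=O_k(b)$ if $|\partial^\beta f|\le Cb\delta^{-|\beta|}$ for $|\beta|\le k$, on a neighborhood of size comparable to $\delta$.

The kernel $m$ is a smooth function of $d_g^2/\delta^2$, and $|\nabla_xd_g^2|=|\nabla_{x'}d_g^2|$. Both $(\partial_x+\partial_{x'})d_g^2$ and $(\Delta_x-\Delta_{x'})d_g^2$ vanish to second order on the diagonal. Hence, for every $k$,
\begin{equation}\label{kernel}
m,\quad(\partial_x+\partial_{x'})m,\quad(\Delta_x-\Delta_{x'})m\quad\text{are all }O_k(\delta^{-n}).
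\end{equation}

Let $\mathcal M$ be the operator with kernel $m$, and let $\bar\sigma_j$ be a Euclidean mollification of $\sigma_j$ at scale $\delta$. Suppose $v$ is bounded and $\gamma_1$--harmonic near $x$. By the Schauder estimates, $v=v_0+O_1(\delta^\alpha)$, where $v_0$ is bounded and harmonic for the constant metric $g(x)$. The kernel of $\mathcal M$ differs by $O_k(\delta^{1-n})$ from the radial kernel for that metric. The mean value property therefore gives
$$
\mathcal M(\sigma_1v)=\sigma_1(x)v_0+O_k(\delta^\alpha).
$$
Consequently $\Delta\mathcal M(\sigma_1v)=O_k(\delta^{\alpha-2})$ and $\mathcal M(\sigma_1v)/\bar\sigma_1=v+O_1(\delta^\alpha)$. Applying this in each variable proves \eqref{reg1}. It also shows that $H=V/(\bar\sigma_1\bar\sigma_2)$, as a function of its first variable, satisfies
\begin{equation}\label{H}
H=K+O_1(\delta^\alpha),\qquad\Delta H=O(\delta^{\alpha-2}).
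\end{equation}

By symmetry it suffices to prove the decomposition \eqref{reg2} for $\Delta_xV$. Let $\varphi=m(x,x')m(y,y')$. By \eqref{kernel},
$$
\Delta_xV=\iint\sigma_1\sigma_2K\Delta_{x'}\varphi+O(1).
$$
Put $s=\sigma_1(x')-\sigma_1(x)=O(\delta^\alpha)$. Integrating in $x'$ and using $\int\sigma_1^2\la\nabla K,\nabla\varphi\ra=0$, we get the identity
$$
\int\sigma_1K\Delta\varphi=\int s\big(K\Delta\varphi+2\la\nabla K,\nabla\varphi\ra\big)+\frac1{\sigma_1(x)}\int s^2\la\nabla K,\nabla\varphi\ra .
$$
Multiply by $\sigma_2(y')$ and integrate in $y'$. By \eqref{H}, with a total error $O(\delta^{2\alpha-2})$, we may drop the last term, replace $K$ by $H$, add the term $s\varphi\Delta H$, and replace $\sigma_2$ by $\bar\sigma_2$. The integrand becomes $s\Delta_{x'}(W\varphi)$, where $W=V/\bar\sigma_1$. The constant part of $s$ integrates to zero. So with $b^{ij}=|g(x')|^{1/2}|g(y')|^{1/2}g^{ij}(x')$,
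$$
\Delta_xV=\iint\sigma_1(x')\,\partial_{x'_i}\big(b^{ij}\partial_{x'_j}(W\varphi)\big)\,dx'\,dy'+O(\delta^{2\alpha-2}).
$$

Since $\sigma_1$ is independent of $y'$, we may replace $\partial_{x'_i}$ here by $\partial_{z'_i}=\partial_{x'_i}+\partial_{y'_i}$. For smooth $b$, and for $\Xi$ supported in the support of $\varphi$, subtracting $\sigma_1(x)$ shows that
\begin{equation}\label{cancel}
\Big|\iint\sigma_1\,b\,\partial_{x'_j}\Xi\Big|\le C\delta^{\alpha-1}\iint\big(|\Xi|+\delta|\partial\Xi|\big).
\end{equation}
Now let $\partial_{z'_i}$ fall on each factor, using
$$
\partial_{z'}\varphi=-\partial_z\varphi+O_1(\delta^{-2n}),\qquad\partial_{z'}W=\bar\sigma_1^{-1}\partial_{z'}V+O_1(\delta^{\alpha-1}).
$$
The term containing $-\partial_z\varphi$ is $\partial_z\cdot F$, where $F^i=-\iint\sigma_1b^{ij}\partial_{x'_j}(W\varphi)$. By \eqref{cancel}, $F=O(\delta^{\alpha-1})$, and the remaining terms are bounded by $C\delta^{2\alpha-2}+C\delta^{\alpha-1}(V^\sharp)^*$.
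\end{proof}

\begin{proof}[Proof of Lemma \ref{bers}]
Make a linear change of variables so that $g(x)$ is Euclidean. The gradient estimate gives $\Delta_0v=\diver F$ with $|F(w)|\le C|w|^{\alpha-m-1}$, where $\Delta_0$ is the flat Laplacian.

Let $E$ be the fundamental solution of $\Delta_0$, and let $k$ be the largest integer with $n-2+k<m-\alpha$. Let $E_k(w,w')$ be the Taylor polynomial of degree $k$ of $E(w-w')$ at $w'=0$, with $E_k=0$ if $k<0$. Integrating over a fixed smaller ball, put
$$
R(w)=-\int\nabla_{w'}\big(E(w-w')-E_k(w,w')\big)\cdot F(w')\,dw'.
$$
Split the integral at $|w'|=|w|/2$ and $|w'|=2|w|$. The inner part is $O(|w|^{\alpha-m})$ because $n-1+k>m-\alpha$. The outer part obeys the same bound because $m-\alpha>\max(0,n-2+k)$, and the middle part by scaling.

The function $v-R$ is harmonic in a punctured ball and is $O(|w|^{-m})$. Its expansion in spherical harmonics therefore has no term of degree less than $-\lfloor m\rfloor$. Let $P$ be the term of that degree. The sum of the other terms is $O(|w|^{\alpha-m})$.
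\end{proof}

\end{document}
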